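\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\AMSE}{\mathrm{AMSE}}

\begin{document}

\title{Phase transition and low noise sensitivity of orthogonal matching pursuit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthogonal matching pursuit (OMP) estimates $\beta\in\R^p$ from $n$ observations $y=X\beta+w$ by adding one variable at a time to a least squares fit. For Gaussian designs with $n/p\to\delta$, the phase transition and the mean square error of convex estimators such as the LASSO are known exactly. For OMP they have been available only from simulation. We determine both. The run of OMP, whose length is proportional to $p$, converges to the unique solution of a free boundary problem for a single Brownian motion. This gives the limiting numbers of true and false selections and the limiting mean square error, for every $\delta$, every noise level and every bounded signal distribution.

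The noiseless solution defines a number $\Lambda$. OMP recovers $\beta$ exactly if $\Lambda<\delta$ and fails if $\Lambda>\delta$. In the first case its optimally stopped risk is $\sigma_w^2\delta\Lambda/(\delta-\Lambda)+o(\sigma_w^2)$ as the noise level $\sigma_w$ tends to zero. Unlike the LASSO threshold, $\Lambda$ depends on the magnitudes of the nonzero coefficients. When they are spread over many scales, OMP approaches both the sample size and the noise sensitivity of an oracle that knows the support.
\end{abstract}

\section{Introduction}

\subsection{Problem statement}

Consider the model $y=X\beta+w$, where $X\in\R^{n\times p}$ is Gaussian and $n/p\to\delta$. Rates of convergence do not separate reasonable estimators in this regime, so a comparison needs exact constants. Weng and Maleki \cite{WM} and Weng, Maleki and Zheng \cite{WMZ} made such a comparison for $\ell_q$-regularized least squares (LQLS) with $1\le q\le2$. They start from an exact formula for the asymptotic mean square error (AMSE). From it they obtain the noiseless phase transition and the expansion of the risk at low noise.

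The other standard way to improve on ordinary least squares is greedy selection. Its basic form is orthogonal matching pursuit \cite{PRK,TG}. Let $X_1,\dots,X_p$ be the columns of $X$, and start from $S_0=\emptyset$. At step $k$, let $\hat\beta^k$ be the least squares estimate supported on $S_k$, and set
\begin{equation}\label{omp}
r^k=y-X\hat\beta^k,\qquad j_k=\argmax_{i\notin S_k}|X_i^\top r^k|,\qquad S_{k+1}=S_k\cup\{j_k\}.
\end{equation}
The run ends when the residual vanishes or no column is left. Simulations show a sharp phase transition for OMP \cite{MD}, but there has been no formula with which to begin the comparison. The estimate does not minimize a convex function, each step is discontinuous in the data, and the number of steps is proportional to $p$. Moreover, a positive fraction of the selections are wrong even in runs that end with exact recovery.

This paper supplies the formula and carries out the comparison. We obtain the following.
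\begin{enumerate}
\item A state evolution for the whole run of OMP, and the AMSE at each stopping level.
\item The phase transition for exact recovery.
\item The exact low noise sensitivity of optimally stopped OMP.
\item Signal distributions for which OMP is nearly as good as the support oracle, and hence better than every LQLS with $1\le q\le 2$.
\end{enumerate}

Section \ref{sec:related} reviews earlier work. Section \ref{sec:frame} sets up the asymptotics and the limiting problem. The results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}.

\subsection{Related work}\label{sec:related}

The phase transition of $\ell_1$ minimization was found through polytope geometry \cite{Don}. The risk of convex estimators was computed by message passing \cite{DMM,BM} and by Gaussian comparison \cite{TAH}. State evolution now covers general first order methods and many structured designs \cite{DSL,GJKP}. Those theorems concern a bounded number of iterations and do not apply to \eqref{omp}.

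For a signal with $s$ nonzero entries, Tropp and Gilbert \cite{TG} showed that OMP succeeds in $s$ steps from $O(s\log p)$ Gaussian measurements. Fletcher and Rangan \cite{FR} obtained the sufficient condition $n>(2+o(1))s\log(p-s)$. Both papers require every selection to be correct, which is too much to ask when $s$ and $n$ are proportional to $p$. Zhang \cite{Zh} allowed $O(s)$ steps and proved recovery under restricted eigenvalue conditions. This reaches the proportional regime without sharp constants. We use his argument for the last few steps of the run. Donoho, Tsaig, Drori and Starck \cite{StOMP} studied a different algorithm, which selects many variables in each of a fixed number of stages.

On the empirical side, Maleki and Donoho \cite{MD} measured the transition of OMP. Donoho and Stodden \cite{DS} found that the closely related forward stepwise regression breaks down near the $\ell_1$ curve, which Donoho and Tanner \cite{DT} list as the first of their three surprises. To our knowledge, neither the transition nor the AMSE of OMP has been derived before.

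Several ingredients of our proof have precedents. Fletcher and Rangan \cite{FR} noticed that the correlation of a null column with the residual is a rescaled Brownian motion, along an idealized run restricted to the true support. Lemma \ref{lem:rep} extends this to all columns along the actual run, by Gaussian conditioning of the kind used in \cite{StOMP,BM11,JB}. Brownian systems in which the extreme particle is removed are known to lead to free boundary problems \cite{DFPS,BBNP}. Our use of tail probabilities follows the inverse first passage problem \cite{CCCS}. Feedback through hitting times also occurs in the supercooled Stefan problem \cite{DNS}, from which we borrow the device of kinetic regularization \cite{BS}. In our problem, particles with different drifts share one boundary, and both the drifts and the removal rate depend on what is removed. Uniqueness therefore needs a new argument, given in Section \ref{sec:unique}.

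\section{The asymptotic framework}\label{sec:frame}

We use the normalization of \cite{WM}.

\begin{definition}
A sequence of instances $\{X,\beta,w\}$, indexed by $p$, is a \emph{converging sequence} if:
\begin{itemize}
\item[-] $n/p\to\delta\in(0,\infty)$, and the entries of $X$ are iid $N(0,1/n)$.
\item[-] $\beta$ is deterministic, $\max_i|\beta_i|\le K$ for a fixed $K$, and the empirical distribution of $\beta$ converges weakly to the law of a random variable $B$. Also $\|\beta\|_0/p\to\epsilon:=\PP(B\ne0)$.
\item[-] $w\sim N(0,\sigma_p^2I_n)$ is independent of $X$, $\sigma_p\to\sigma_w\ge0$, and $v_0:=\E B^2+\delta\sigma_w^2>0$.
\end{itemize}
\end{definition}

OMP is usually stopped when the residual falls below a given level. Accordingly we put
\[
T_k=\frac{p^2}{n\|r^k\|^2},\qquad k(t)=\min\{k:T_k\ge t\}.
\]
The empty model and the full model correspond to the levels
\[
t_0=\frac1{\delta v_0}\qquad\text{and}\qquad t_*=\frac1{\delta(\delta-1)_+\sigma_w^2}\in(t_0,\infty].
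\]

\begin{definition}
For $t\in(t_0,t_*)$, let $\AMSE(t,\sigma_w)$ be the limit in probability of $\|\hat\beta^{k(t)}-\beta\|^2/p$. The optimally stopped risk is $\AMSE_*(\sigma_w)=\inf_t\AMSE(t,\sigma_w)$.
\end{definition}

We now describe the limit. Let $W$ be a standard Brownian motion in a filtration for which $B$ is measurable at time $0$. Given a continuous deterministic function $M$ and a stopping time $\tau\ge t_0$, write
\[
Z_t=W_t+BM(t),\qquad \kappa(t)=\PP(\tau\le t),\qquad v(t)=\E[B^2;\tau>t]+\delta\sigma_w^2,
\]
and let $\theta(t)$ be the essential supremum of $|Z_t|$ on the event $\{\tau>t\}$.

\begin{definition}\label{def:SE}
The pair $(M,\tau)$ solves the \emph{state evolution} on $[t_0,t_2)$ if $\kappa<\min(1,\delta)$ on this interval and, for every $t$ in it,
\begin{align}
&|Z_\tau|=\theta(\tau)\quad\text{a.s. on }\{\tau\le t\},\label{S1}\\
&\E[Z_\tau^2;\tau\le t]=\int_{t_0}^t(\delta-\kappa(s))\,ds,\label{S2}\\
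&\E[BZ_t;\tau>t]+\delta\sigma_w^2M(t)=1.\label{S3}
\end{align}
\end{definition}

Here $Z_t$ stands for the rescaled correlation between the residual and a typical column, whose coefficient is $B$. The column is selected at the time $\tau$ when $|Z|$ reaches the moving threshold $\theta$. In differential form (Lemma \ref{lem:elem}),
\begin{equation}\label{diff}
\kappa'(t)=\frac{\delta-\kappa(t)}{\theta(t)^2},\qquad v(t)M'(t)=\frac{d}{dt}\E[BZ_\tau;\tau\le t],\qquad M(t_0)=\frac1{v_0}.
\end{equation}
So the threshold must move in such a way that the flux through it equals $(\delta-\kappa)/\theta^2$.

\section{Our main contributions}\label{sec:main}

\subsection{State evolution and AMSE}

\begin{theorem}\label{thm:SE}
The state evolution has a solution on $[t_0,t_*)$. On this interval $M$ is unique, and $\tau$ is an almost surely unique stopping time of the filtration $(\mathcal F_t)$ generated by $B$ and $W$. For every converging sequence and every $t\in(t_0,t_*)$, the empirical distribution of the pairs
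\[
\big(\beta_i,\ \one\{i\in S_{k(t)}\}\big),\qquad 1\le i\le p,
\]
converges weakly in probability to the law of $(B,\one\{\tau\le t\})$.
\end{theorem}

We set $\tau=\infty$ if there is no selection before $t_*$. The theorem says that after $\kappa(t)p$ steps, $\|r\|^2/n$ is close to $1/(\delta^2t)$ and about $\PP(B=0,\tau\le t)\,p$ selections are false.

The estimation error requires one more equation, which is linear. Fix $t\in(t_0,t_*)$. For $H\in L^2(\mathcal F_{\tau\wedge t})$, write $\Phi_s=\E[H\mid\mathcal F_s]$ and $d\Phi_s=\Psi_s\,dW_s$, and put
\begin{equation}\label{ag}
\alpha(s)=\frac{\E\Psi_s-1/t}{\delta-\kappa(s)},\qquad \gamma(s)=\frac{\E[HB;\tau>s]+\delta\sigma_w^2}{v(s)}.
\end{equation}
The equation is
\begin{equation}\label{Heq}
H=\big(\alpha(\tau)Z_\tau+\gamma(\tau)B\big)\one\{\tau<t\}+B\,\one\{\tau\ge t\}.
\end{equation}

\begin{theorem}\label{thm:amse}
Equation \eqref{Heq} has a unique solution. For every converging sequence, $\AMSE(t,\sigma_w)$ exists and equals
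\begin{equation}\label{amse}
\E\Phi_{t_0}^2+\int_{t_0}^t\frac{\delta\,\E\Psi_s^2}{\delta-\kappa(s)}\,ds
+\int_{t_0}^t\frac{\delta\big(\E[(\Phi_s-\gamma(s)B)^2;\tau>s]+\delta\sigma_w^2(1-\gamma(s))^2\big)}{(\delta-\kappa(s))^2}\,d\kappa(s).
\end{equation}
\end{theorem}

The proofs are in Sections \ref{sec:pf1} and \ref{sec:pf2}. Neither theorem assumes sparsity, so both cover the dense oversampled systems of \cite{WM} with bounded signals.

\subsection{Phase transition}

Let $\epsilon>0$, take the solution with $\sigma_w=0$, and define
\[
\Lambda=\PP(B\ne0\text{ or }\tau<\infty)=\epsilon+\PP(B=0,\ \tau<\infty).
\]
This number depends only on $\delta$ and the law of $B$.

\begin{theorem}\label{thm:PT}
Consider a converging sequence with $w=0$. The length of the run, divided by $p$, converges in probability to $\min(\Lambda,\delta)$.
\begin{enumerate}
\item If $\Lambda<\delta$, then OMP returns exactly $\beta$ with probability tending to one.
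\item If $\Lambda>\delta$, there is $c>0$ such that $\min_k\|\hat\beta^k-\beta\|^2\ge cp$ with probability tending to one.
\end{enumerate}
Moreover, $\Lambda<\delta$ if and only if $\int_{t_0}^\infty\theta(t)^{-2}\,dt<\infty$.
\end{theorem}

The proof is in Section \ref{sec:pf3}.

\subsection{Low noise sensitivity}

\begin{theorem}\label{thm:noise}
Let $\epsilon>0$. If $\Lambda<\delta$, then as $\sigma_w\to0$,
\[
\AMSE_*(\sigma_w)=\frac{\delta\Lambda}{\delta-\Lambda}\,\sigma_w^2+o(\sigma_w^2).
\]
If $\Lambda>\delta$, then $\liminf_{\sigma_w\to0}\AMSE_*(\sigma_w)>0$.
\end{theorem}

The proof is in Section \ref{sec:pf4}. The leading term is the risk of least squares on $\Lambda p$ variables that contain the support and are chosen in advance. The wrong selections thus cost their number, and nothing more to this order. For a dense signal and $\delta>1$ we have $\Lambda=1$. The leading term is then $\sigma_w^2/(1-1/\delta)$, the value found in \cite{WM} for least squares and for LQLS.

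\subsection{Implications for the comparison with LQLS}

For sparse signals, optimally tuned LQLS has its transition at $\delta=M_q(\epsilon)$, and its low noise sensitivity is $\delta M_q(\epsilon)/(\delta-M_q(\epsilon))$ \cite{DMM,WMZ}. Here $M_q=1$ for $1<q\le2$, while $M_1(\epsilon)\in(\epsilon,1)$ is the Donoho--Tanner curve. Neither depends on the magnitudes of the nonzero entries. By Theorem \ref{thm:noise}, comparing OMP with the LASSO at low noise amounts to comparing $\Lambda$ with $M_1(\epsilon)$.

\begin{theorem}\label{thm:range}
Fix $0<\epsilon<\min(1,\delta)$. Given $B\ne0$, let $|B|$ be uniform on $\{2^{-1},\dots,2^{-J}\}$. There are $c,C>0$, depending only on $\epsilon$ and $\delta$, such that for all large $J$,
\[
\epsilon<\Lambda\le\epsilon+Ce^{-cJ}.
\]
\end{theorem}

The proof is in Section \ref{sec:pf5}. For every $\delta>\epsilon$, OMP therefore recovers these signals once $J$ is large, including throughout the range $\epsilon<\delta<M_1(\epsilon)$ in which $\ell_1$ minimization fails. Its sensitivity tends to the oracle value $\delta\epsilon/(\delta-\epsilon)$. In particular, the transition of OMP is not the Donoho--Tanner curve.

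Some questions remain open. We do not decide whether recovery occurs when $\Lambda=\delta$, and we do not prove that $\{\delta:\Lambda<\delta\}$ is an interval. The proofs use the boundedness of $B$. They also do not cover variants of \eqref{omp} that divide the correlations by column norms, such as forward stepwise regression.

\section{Proofs of our main results}\label{sec:proofs}

\subsection{Notations and preliminaries}

The letters $c,C$ denote positive constants that do not depend on $p$. We abbreviate ``with probability tending to one'' to whp. The symbol $\tilde O$ hides powers of $\log p$.

We treat the noise as a column that is never selected. Let $A_i=\sqrt nX_i$ for $i\ge1$, write $w=\sigma_pA_0$ with $A_0\sim N(0,I_n)$, and put $\beta_0=\sigma_p\sqrt n$. Then $A=(A_0,\dots,A_p)$ is a standard Gaussian matrix and $\sqrt n\,y=\sum_{i=0}^p\beta_iA_i$. Define
\[
I_k=\{0,\dots,p\}\setminus S_k,\qquad V_k=\sum_{i\in I_k}\beta_i^2,\qquad z_i^k=\sqrt{T_k}\;\frac{A_i^\top r^k}{\|r^k\|}\quad(i\in I_k).
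\]
Note that $\sum_{i\in I_k}\beta_iz_i^k=p$. Let $\Pi_k$ be the projection of $\R^{I_k}$ onto the orthogonal complement of $(\beta_i)_{i\in I_k}$. Let $\tilde A_i^k$ be the component of $A_i$ orthogonal to the columns in $S_k$. Within a step we write $j=j_k$ and often omit $k$.

\begin{lemma}\label{lem:RE}
Fix $\kappa_1<\delta$. There are $c,C$, depending only on $\kappa_1$ and $\delta$, such that whp $\|A\|\le C\sqrt p$ and, for all $S\subset\{1,\dots,p\}$ with $|S|\le\kappa_1p$,
\[
\sigma_{\min}(A_S)\ge c\sqrt p,\qquad n\,\mathrm{dist}^2(y,\mathrm{span}\,A_S)\ge cp\sum_{i\notin S}\beta_i^2 .
\]
\end{lemma}

\begin{proof}
The norm bound is standard. We use $\PP(\chi_m^2\le\eta^2m)\le(C\eta)^m$. For fixed $S$, the left side of the last inequality is distributed as $\chi^2_{n-|S|}\sum_{i\notin S}\beta_i^2$. For the singular value, take an $\eta$-net of the unit sphere with $(3/\eta)^{|S|}$ points. Given the norm bound, each assertion fails with probability at most $C^p\eta^{n-|S|}$ for a suitable $c=c(\eta)$. For small $\eta$ we can sum over all $S$.
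\end{proof}

The next lemma identifies OMP, at finite $n$ and $p$, with a system of Brownian particles.

\begin{lemma}\label{lem:rep}
The run can be coupled with independent Brownian motions $W_0,\dots,W_p$ and independent chi variables $\chi_n,\chi_{n-1},\dots$ so that $T_0=p^2/(V_0\chi_n^2)$ and, as long as the residuals are nonzero,
\begin{gather}
z_i^k=W_i(T_k)+\beta_iM_k,\qquad M_k=\frac{p-\sum_{i\in I_k}\beta_iW_i(T_k)}{V_k},\label{rep1}\\
T_{k+1}=T_k+\frac{(z_j^k)^2}{\xi_k^2},\qquad \xi_k^2=\frac{V_{k+1}}{V_k}\chi_{n-k-1}^2.\label{rep2}
\end{gather}
Given the past and $\xi_k$, the variables $g_i=\xi_k(W_i(T_{k+1})-W_i(T_k))/z_j^k$, $i\in I_{k+1}$, are independent standard normal, and
\begin{equation}\label{R}
R_i^k:=\frac{\langle\tilde A_i^k,\tilde A_j^k\rangle}{\|\tilde A_j^k\|^2}
=\frac{T_k}{T_{k+1}}\Big(\frac{z_j^kz_i^k}{T_k\xi_k^2}-\frac{\beta_j\beta_i}{V_{k+1}}-\frac{(\Pi_{k+1}g)_i}{\xi_k}\Big).
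\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H_k$ be generated by $y$, the first $k$ selections, and the projections of all columns on $E_k=\mathrm{span}(y,A_{S_k})$. It determines $e=r^k/\|r^k\|$, $z^k$ and $j$. We claim that, conditionally on $\mathcal H_k$,
\begin{equation}\label{cond}
(\tilde A_i^k)_{i\in I_k}\ \overset{d}{=}\ T_k^{-1/2}e\,(z^k)^\top+G\Pi_k,
\end{equation}
where $G$ has independent standard Gaussian columns in $E_k^\perp$, a space of dimension $n-k-1$. For $k=0$ this follows by conditioning on $y$. The same conditioning gives $z^0=p\beta/V_0+\sqrt{T_0}\,\Pi_0g$ with $g$ standard normal.

Assume \eqref{cond}, and write $\tilde A_j=T_k^{-1/2}z_je+\xi f$ with $f$ a unit vector in $E_k^\perp$. Then $\xi$ has the law in \eqref{rep2}. In an orthonormal basis of $E_k^\perp$, the rows of $G\Pi_k$ are independent with covariance $\Pi_k$. Given that the $j$th entry of a row is $x$, its other entries have means $-x\beta_j\beta_i/V_{k+1}$ and covariance $\Pi_{k+1}$. Now condition on column $j$ and use a basis that contains $f$. The rows orthogonal to $f$ give \eqref{cond} for $k+1$. The remaining row is independent of them and equals
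\[
f^\top\tilde A_i=-\xi\beta_j\beta_i/V_{k+1}-(\Pi_{k+1}g)_i,
\]
with a fresh standard normal vector $g$. Plane geometry gives
\[
\frac{r^{k+1}}{\|r^{k+1}\|^2}=\frac1{\|r^k\|}\Big(e-\frac{z_j}{\sqrt{T_k}\,\xi}f\Big).
\]
This yields \eqref{rep2}, \eqref{R} and
\[
z_i^{k+1}=z_i^k+z_j\big(\beta_j\beta_i/V_{k+1}+(\Pi_{k+1}g)_i/\xi\big).
\]
The variables $z_jg_i/\xi$ have conditional variance $T_{k+1}-T_k$, so they can be realized as Brownian increments. Then $z^k-W(T_k)$ is a multiple of $(\beta_i)_{i\in I_k}$, and the multiple is fixed by $\sum\beta_iz_i^k=p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:SE}}\label{sec:pf1}

\subsubsection{Roadmap}

We first show that every limit point of the particle system solves the state evolution. It then remains to prove uniqueness, without knowing that $\theta$ is regular. For this we construct approximate solutions with error $e^{-cL^2}$ whose thresholds move outward at speed at most $L$. Comparing an arbitrary solution with such an approximation amplifies the error by at most $e^{CL^{3/2}}$. Hence every solution is the limit of the same approximations.

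\subsubsection{Limit points}

Fix $t_2\in(t_0,t_*)$. Let $\tau_i=T_k\wedge t_2$ if $i=j_k$, and $\tau_i=t_2$ if $i$ is never selected. Let $\mu_p$ be the empirical law of $(\beta_i,W_i,\tau_i)$, $1\le i\le p$. Its $(B,W)$ marginal converges, together with all moments of $\sup_{t\le t_2}|W_t|$, so $\mu_p$ is tight.

\begin{lemma}\label{lem:bounds}
There is $\kappa_1<\min(1,\delta)$ such that whp $k(t_2)\le\kappa_1p$ and, uniformly in $k<k(t_2)$,
\[
V_{k+1}\ge cp,\quad |M_k|\le C,\quad c\le|z_{j_k}^k|\le C\sqrt{\log p},\quad \xi_k^2=(1+o(1))(n-k).
\]
\end{lemma}

\begin{proof}
Suppose that $T_k\le t_2$. Since $n\|r^k\|^2\le\|A\|^2V_k$, we have $V_k\ge cp$. This gives the bound on $V_{k+1}$ and, by \eqref{rep1}, the upper bounds on $M_k$ and $z_j$. The estimate of $\xi_k$ holds as long as $n-k\ge cp$.

By the uniform law of large numbers, the fraction of indices with $|W_i(t)+\beta_iM|\le a$ is at most $Ca+o(1)$, uniformly in $t\in[t_0/2,t_2]$ and $|M|\le C$. Hence $|z_j|\ge c(1-k/p)-o(1)$.

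It remains to find $\kappa_1$. If $\delta<1$, then $|z_j|\ge c$ with $c$ independent of $\kappa_1$. By \eqref{rep2}, $\kappa_1p$ steps would advance the clock by $c\log(\delta/(\delta-\kappa_1))$, which exceeds $t_2$ when $\kappa_1$ is close to $\delta$. If $\delta\ge1$, apply the chi-square representation in the proof of Lemma \ref{lem:RE} and a union bound to the sets of size $k=\lfloor\kappa_1p\rfloor$. This gives $1/T_k\le\delta\sigma_w^2(\delta-1)+a(\kappa_1)$ whp, where $a(\kappa_1)\to0$ as $\kappa_1\to1$. So $T_k>t_2$ when $\kappa_1$ is close to $1$.
\end{proof}

\begin{lemma}\label{lem:limit}
Every limit in distribution $\mu$ of $\mu_p$ is almost surely the law of $(B,W,\tau)$ for a solution on $[t_0,t_2)$.
\end{lemma}

\begin{proof}
Reveal the chi variables at time $0$. Then the $\tau_i$ are stopping times of the joint filtration of the $W_i$. For $s<t$, $a\in\R$ and bounded continuous $h$, the $\mu_p$-integral of
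\[
h(B,W_{\cdot\wedge s},\tau\wedge s)\big(e^{\mathrm ia(W_t-W_s)}-e^{-a^2(t-s)/2}\big)
\]
has second moment $O(1/p)$. So under $\mu$, $W$ is a Brownian motion in a filtration for which $\tau$ is a stopping time.

By Skorokhod representation we may assume almost sure convergence. Lemma \ref{lem:bounds} gives $c/p\le T_{k+1}-T_k\le\tilde O(1/p)$. Hence $\tau$ has no atoms in $[t_0,t_2)$. By \eqref{rep1}, $M_k-M(T_k)\to0$ uniformly for $T_k$ bounded away from $t_2$, where
\[
M(t)=\frac{1-\E_\mu[BW_t;\tau>t]}{v(t)}.
\]
This function is continuous and satisfies \eqref{S3}. Summing the identities $(z_j^k)^2=\xi_k^2(T_{k+1}-T_k)$ gives \eqref{S2}.

Let $(Z',\tau')$ be an independent copy of $(Z,\tau)$. The event $\{\tau<\tau',\ |Z'_\tau|>|Z_\tau|\}$ is open, and the greedy rule excludes it at finite $p$. It is therefore null, so $|Z_\tau|\ge\theta(\tau)$ a.s.\ on $\{\tau<t_2\}$. Conversely, every point in the support of $\mu$ satisfies $|Z_s|\le\theta(s)$ for all $s<\tau$. Hence $|Z_\tau|\le\liminf_{s\uparrow\tau}\theta(s)$. For any function $\theta$, the inequality $\theta(t)<\liminf_{s\uparrow t}\theta(s)$ holds at only countably many $t$. As $\tau$ has no atoms, \eqref{S1} follows.
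\end{proof}

\subsubsection{Uniqueness}\label{sec:unique}

Take any solution on $[t_0,t_2)$ and any $t_1\in(t_0,t_2)$. By \eqref{S3}, $v(t_1)>0$. Choose $\kappa_1$ and $v_1$ with $\kappa(t_1)<\kappa_1<\min(1,\delta)$ and $0<v_1<v(t_1)$. Put $\theta_0=(1-\kappa_1)\sqrt{\pi t_0/2}$ and $f=(\delta-\kappa)/\theta^2$.

\begin{lemma}\label{lem:elem}
On $[t_0,t_1]$, the function $\theta$ is integrable and at least $\theta_0$. The functions $\kappa,v,M$ are Lipschitz, and \eqref{diff} holds almost everywhere.
\end{lemma}

\begin{proof}
The density of $Z_t$ is at most $(2\pi t_0)^{-1/2}$, so $\theta\ge\theta_0$. By \eqref{S1} and \eqref{S2}, $\theta^2d\kappa=(\delta-\kappa)dt$. Hence $d\kappa=f\,dt$ and $\int\theta(\delta-\kappa)dt=\E[|Z_\tau|^3;\tau\le t_1]<\infty$. Optional stopping turns \eqref{S3} into $vM=1+\E[BW_\tau;\tau\le t]$. Differentiation gives the equation for $M$, and $|M'|\le K\theta f/v\le C$.
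\end{proof}

\paragraph{The approximate solution.}
Let $L$ be large and $\eta=e^{-L^2}$. In the rest of this section constants do not depend on $L$, and $e_L$ denotes any quantity bounded by $Ce^{-cL^2}$. The equations are invariant under $(B,W)\mapsto(-B,-W)$, so in the following construction we take $B$ symmetric.

For $|b|\le K$, let $G_b$ be the $N(b/v_0,t_0)$ density. Fix a smooth concave $\zeta:[0,\infty)\to[0,1]$ that is eventually equal to $1$ and has $\zeta(0)=0$ and $\zeta''(0)=-\zeta'(0)$. On $[-L,L]$ define
\[
\zeta_b(x)=\zeta\big(2(L-b/v_0)(L-x)/t_0\big)\quad(x\ge0),\qquad \zeta_b(x)=\zeta_{-b}(-x)\quad(x\le0),
\]
and set $\zeta_b=0$ elsewhere. Then $\zeta_b$ is concave on $[-L,L]$ and equals $1$ on $[-L+1,L-1]$. The function $G_b\zeta_b$ and its second derivative vanish at $\pm L$.

We seek $\hat\theta$, $\hat M$ and $u_b$ such that
\begin{equation}\label{pde}
\partial_tu_b=\tfrac12\partial_x^2u_b-b\hat M'\partial_xu_b\quad(|x|<\hat\theta(t)),\qquad u_b(\pm\hat\theta(t),t)=0,\qquad u_b(\cdot,t_0)=G_b\zeta_b .
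\end{equation}
Put
\[
\hat\kappa=1-\E\!\int u_B\,dx,\quad \hat v=\delta\sigma_w^2+\E B^2\!\!\int u_B\,dx,\quad \hat f=\frac{\delta-\hat\kappa}{\hat\theta^2},\quad \varphi=\E|\partial_xu_B(\hat\theta,t)| .
\]
By symmetry, $\varphi=\hat\kappa'$ is the total flux through the two boundaries. We require $\hat\theta(t_0)=L$, $\hat M(t_0)=1/v_0$ and
\begin{equation}\label{ode}
\hat\theta'=\min\Big\{L,\ \max\Big\{\frac{\varphi-\hat f}\eta,\ -\frac{t-t_0}{\eta^2}\Big\}\Big\},\qquad
\hat M'=\min\Big\{1,\frac{t-t_0}\eta\Big\}\frac{\hat\theta\,\E[B|\partial_xu_B(\hat\theta,t)|]}{\hat v}.
\end{equation}
We stop at the first time $\hat t$ at which $t=t_1$, $\hat\kappa=\kappa_1$ or $\hat v=v_1$. Until then $u_b\le C$, $\theta_0\le\hat\theta\le CL$ and $cL^{-2}\le\hat f\le C$.

Existence follows from Schauder's fixed point theorem. Truncate $\hat\theta$ below at $\theta_0/2$, $\hat v$ below at $v_1$, and $\hat M'$ at $\pm1/\eta$. Then integrating \eqref{ode} maps a compact convex set of uniformly Lipschitz pairs $(\hat\theta,\hat M)$ into itself. In the variable $x/\hat\theta$, the $W^{2,1}_r$ estimates for the linear Dirichlet problem \cite[Ch.~IV]{LSU} bound a H\"older norm of $\partial_xu_b$, uniformly in $b$ and in the pair. Together with uniqueness for the linear problem, this makes the map continuous.

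At a fixed point, $\hat\theta'$ and $\hat M'$ are H\"older on $[t_0,\hat t]$. They vanish at $t_0$, because $\varphi(t_0)=e_L<\hat f(t_0)$. So the compatibility conditions hold at the corners, and by the Schauder estimates $\partial_x^2u_b$ and $\partial_tu_b$ are continuous on the closed domain. The next lemma shows in particular that the truncation of $\hat M'$ is never active. Let
\[
\omega(t)=L\quad(t<t_0+L^{-10}),\qquad \omega(t)=\log L\quad(t\ge t_0+L^{-10}).
\]

\begin{lemma}\label{lem:apriori}
For large $L$, on $[t_0,\hat t]$,
\[
\varphi<\hat f+\eta L,\qquad |\hat M'|\le C,\qquad \int_{t_0}^{\hat t}|\varphi-\hat f|\,dt\le e_L,\qquad \hat\theta\le C\omega,
\]
and $\E B\int xu_B\,dx+\delta\sigma_w^2\hat M=1+e_L$.
\end{lemma}

\begin{proof}
Suppose that $\varphi=\hat f+\eta L$ for the first time at $s>t_0$. Then $\hat\theta'(s)=L$, and $|\hat M'|\le C$ on $[t_0,s]$. We derive a contradiction in three steps, working on $[t_0,s]$.

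\emph{Step 1: a bound on second derivatives.} We claim that
\begin{equation}\label{semi}
\partial_x^2u_b\le\lambda|\partial_xu_b|,\qquad\lambda=CL .
\end{equation}
At $t_0$ this follows from $G_b''\le CL|G_b'|$, $|G_b'|\le CLG_b$, $\zeta_b''\le0$ and $G_b'\zeta_b'\ge0$. Differentiating the boundary condition gives
\begin{equation}\label{bdry}
\partial_x^2u_b=2(\hat\theta'\mp b\hat M')|\partial_xu_b|\qquad\text{at }x=\pm\hat\theta,
\end{equation}
so \eqref{semi} holds there too. Each $u_b(\cdot,t)$ is log-concave, since Gaussian convolution and restriction to an interval preserve log-concavity \cite{Pre}. Therefore $\partial_xu_b\ne0$ wherever $\partial_x^2u_b>0$. So the function $\partial_x^2u_b-\lambda|\partial_xu_b|$ solves the equation in \eqref{pde} on the set where it is positive. The maximum principle gives \eqref{semi}.

\emph{Step 2: a gradient bound.} Let $\psi(u)=L^{-3}(1+L^{15/4}u)^{29/30}$. For $0\le u\le C$,
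\begin{equation}\label{psi}
\psi'\le L^{3/4},\qquad \psi''<0,\qquad \psi'^2=29\,\psi|\psi''|,\qquad \psi|\psi''|\ge cL^{5/4}.
\end{equation}
Fix a smooth positive function $h$ with $h(x)=x^{-2}$ for $|x|\ge\theta_0$. Let $\Gamma=(\delta-\hat\kappa(t))h(x)+\eta L-\psi(0)$. On our domain,
\[
|\partial_t\Gamma|+|\partial_x\Gamma|+|\partial_x^2\Gamma|\le Ch\le C\Gamma .
\]
We claim that
\begin{equation}\label{bern}
P:=\E(-\partial_xu_B)_+-\E\psi(u_B)-\Gamma\le0 .
\end{equation}
On the right boundary $P=\varphi-\hat f-\eta L\le0$. On the left boundary the first term vanishes. At time $t_0$ we have $|\partial_xu_b|\le L^{5/8}u_b^{29/30}\le\psi(u_b)$ for $|x|\le L-1$, and $|\partial_xu_b|\le e_L\le\Gamma$ for the other $x$.

Suppose that $P$ has a positive maximum. Let $\mathcal E$ be the set of $b$ for which $\partial_xu_b<0$ at the maximum point. Replace the first term of $P$ by the smooth function $m=-\E[\partial_xu_B;B\in\mathcal E]$. The point is still a maximum, and there $m>\E\psi(u_B)+\Gamma$. At this point put
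\[
Q=\E\big[|\psi''(u_B)|(\partial_xu_B)^2\big],\qquad R=\E\big[\psi'(u_B)|\partial_xu_B|\big].
\]
By \eqref{psi}, $R\le\sqrt{29\,mQ}$. The first order condition gives $|\partial_xm|\le R+Cm$. With \eqref{semi},
\[
\E\big[|\partial_x^2u_B|;B\in\mathcal E\big]\le2\lambda m+\partial_xm\le CLm+R .
\]
The operator $\partial_t-\frac12\partial_x^2$ is nonnegative at a maximum. By \eqref{pde}, this implies
\[
\tfrac12Q\le C\,\E\big[|\partial_x^2u_B|;B\in\mathcal E\big]+CR+Cm\le CLm+C\sqrt{mQ},
\]
so $Q\le CLm$. On the other hand, Cauchy--Schwarz and \eqref{psi} give
\[
m^2\le Q\,\E|\psi''(u_B)|^{-1}\le CL^{-5/4}Q\,\E\psi(u_B)\le CL^{-1/4}m^2 .
\]
This is impossible for large $L$, and \eqref{bern} follows.

\emph{Step 3: the contradiction.} By \eqref{bern}, the function $-\E\partial_xu_B-\E\psi(u_B)-\Gamma$ is nonpositive. It vanishes at $(\hat\theta(s),s)$, so its $x$-derivative there is nonnegative. Hence $\E\partial_x^2u_B\le(L^{3/4}+C)\varphi$ at that point. By \eqref{bdry}, the left side is at least $2(L-C)\varphi$. This contradiction proves the first two assertions.

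It follows that $\varphi-\hat f=\eta\hat\theta'$ for $t\ge t_0+C\eta$. Since $\hat\theta'\le L$ and $\hat\theta>0$, the total variation of $\hat\theta$ is at most $CL$. This gives the integral bound. The derivative of $\E B\int xu_B+\delta\sigma_w^2\hat M$ is bounded and vanishes after $t_0+\eta$, which gives the last assertion.

Finally, suppose that $\hat\theta(t)>1+\log L$ for some $t\ge t_0+L^{-10}$. Then $\hat\theta>\log L$ on $[t-L^{-10},t]$, and mass at least $cL^{-12}-e_L$ is absorbed in that interval. But the probability that $|W+B\hat M|$ reaches $\log L$ by time $\hat t$ is at most $Ce^{-c\log^2L}$. So $\hat\theta\le C\omega$.
\end{proof}

\paragraph{The comparison.}
On the probability space of the given solution, put $\hat Z=W+B\hat M$. Using an independent uniform variable, set $\hat\tau=t_0$ with conditional probability $1-\zeta_B(\hat Z_{t_0})$. Otherwise let $\hat\tau$ be the first time at which $|\hat Z|=\hat\theta$, or $\infty$ if there is none. Then $u_b(\cdot,t)$ is the density of $\hat Z_t$ on $\{\hat\tau>t\}$ given $B=b$.

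\begin{lemma}\label{lem:compare}
For large $L$ we have $\hat t=t_1$, and $\E|\tau\wedge t_1-\hat\tau\wedge t_1|\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
We work on $[t_0,\hat t]$. Write $\Delta_\theta=|\theta-\hat\theta|$, and define $\Delta_M$ and $\Delta_\kappa$ likewise. Let
\begin{gather*}
D(t)=\E\big[(1+Z_t^2)\,|\one\{\tau>t\}-\one\{\hat\tau>t\}|\big],\qquad F(t)=\PP(\tau\le t<\hat\tau),\\
U(x,t)=\PP(|Z_t|>x,\tau>t)-\PP(|Z_t|>x,\hat\tau>t),\qquad \mathcal U(t)=\int_0^\infty3x^2|U(x,t)|\,dx .
\end{gather*}
Both terms of $U$ involve the same process $Z$.

\emph{Elementary bounds.} Subtracting the two versions of \eqref{S3} gives the first inequality below. Comparing $\kappa'=f$ with $\hat\kappa'=\varphi$ gives the second:
\begin{equation}\label{c1}
\Delta_M\le CD+e_L,\qquad \Delta_\kappa(t)\le C\int_{t_0}^t(\Delta_\theta+D)\,ds+e_L .
\end{equation}
Next,
\[
D=2\E[1+Z_t^2;\tau\le t<\hat\tau]+\hat\kappa-\kappa+\int_0^\infty2xU\,dx .
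\]
We have $|Z_t|\le C\omega$ on $\{\hat\tau>t\}$, and $|U|\le2F+\Delta_\kappa$. Therefore
\begin{equation}\label{c2}
D\le C(\omega^2F+\Delta_\kappa+\mathcal U).
\end{equation}
If $\tau=s<\hat\tau$, then $\hat Z_s$ is within $a=\Delta_\theta(s)+K\Delta_M(s)$ of one of the boundaries $\pm\hat\theta$. Relative to the drift, that boundary recedes at speed at most $CL$. The law of the maximum of a Brownian motion with drift gives
\[
\PP\Big(\sup_{u\le r}(W_u-CLu)\le a\Big)\le Ca(r^{-1/2}+L).
\]
By the strong Markov property and $\kappa'\le C$,
\begin{equation}\label{c3}
F(t)\le C\int_{t_0}^t\big(\Delta_\theta(s)+\Delta_M(s)\big)\big((t-s)^{-1/2}+L\big)\,ds .
\end{equation}

\emph{Control of $\Delta_\theta$.} By It\^o's formula, in the sense of distributions on $x>0$,
\[
\partial_tU=\tfrac12\partial_x^2U-f\one\{x<\theta\}+\hat f\one\{x<\hat\theta\}+\mathcal R .
\]
The remainder has two parts. The drift $BM'$ contributes a function whose integral against $x^2$, in absolute value, is at most $CD$. The other part is the error made in replacing the absorption term of $\hat\tau$ by $\hat f\one\{x<\hat\theta\}$. That term lies between $\varphi\one\{x<\hat\theta-K\Delta_M\}$ and $\varphi\one\{x\le\hat\theta+K\Delta_M\}$, and $\varphi\hat\theta^2\le C$. Hence
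\[
\int_0^\infty x^2|\mathcal R|\,dx\le C(D+\Delta_M)+CL^3|\varphi-\hat f| .
\]
We apply Kato's inequality, $(\partial_t-\frac12\partial_x^2)|U|\le\sign(U)(\partial_t-\frac12\partial_x^2)U$. We test it against $3(x-a)_+^2$ and let $a\to0$. The diffusion term contributes $3\int|U|\le CD$.

Suppose that $\theta>\hat\theta$. By the definition of $\theta$, $U>0$ on $(\hat\theta+K\Delta_M,\theta)$. The two absorption terms therefore contribute at most
\[
|f-\hat f|\hat\theta^3-f(\theta^3-\hat\theta^3)+C\Delta_M\le-(\delta-\kappa)(\theta-\hat\theta)+\hat\theta\Delta_\kappa+C\Delta_M .
\]
If $\theta\le\hat\theta$, then $U<0$ on $(\theta,\hat\theta-K\Delta_M)$ because the $u_b$ are positive. The same calculation applies with the roles exchanged. Altogether,
\begin{equation}\label{c4}
\mathcal U'+(\delta-\kappa_1)\Delta_\theta\le C(D+\omega\Delta_\kappa)+CL^3|\varphi-\hat f|+e_L,\qquad \mathcal U(t_0)\le e_L .
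\end{equation}

\emph{Closing the estimates.} Let $\|h\|_*=\int_{t_0}^{\hat t}e^{-L^{3/2}(t-t_0)}|h|\,dt$. Put $N=\|\Delta_\theta\|_*+\|D\|_*$ and $Y=\|\omega^2(F+\Delta_\kappa)\|_*$. As $L\to\infty$,
\[
\sup_s\int_s^{t_1}e^{-L^{3/2}(t-s)}\omega(t)^2\big((t-s)^{-1/2}+L\big)\,dt\to0 .
\]
So \eqref{c1} and \eqref{c3} give $Y\le o(1)N+e_L$. From \eqref{c2} and \eqref{c4},
\[
\|D\|_*\le C(Y+\|\mathcal U\|_*),\qquad L^{3/2}\|\mathcal U\|_*+c\|\Delta_\theta\|_*\le C(Y+\|\mathcal U\|_*)+e_L .
\]
Hence $N\le CY+e_L$, and so $N\le e_L$. Removing the weight gives
\[
\int_{t_0}^{\hat t}D\,dt\le Ce^{CL^{3/2}-cL^2}\to0 .
\]
The functions $\kappa-\hat\kappa$ and $v-\hat v$ are $C$-Lipschitz, start from $e_L$, and are bounded by $CD$. They therefore tend to zero uniformly, and $\hat t=t_1$. Finally, $\E|\tau\wedge t_1-\hat\tau\wedge t_1|\le\int D\,dt$.
\end{proof}

Given two solutions, choose $\kappa_1$ and $v_1$ to suit both. Outside an event of probability $e_L$, $\hat\tau$ is a fixed stopping time of $(\mathcal F_t)$. By Lemma \ref{lem:compare}, $\tau\wedge t_1$ is a stopping time of this filtration and is the same function of $(B,W)$ for both solutions. Then \eqref{S3} determines $M$.

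Lemma \ref{lem:limit} gives existence for each $t_2<t_*$, and uniqueness lets us join these solutions. It also shows that, for each $t_1<t_*$, the empirical law of $(\beta_i,W_i,\tau_i\wedge t_1)$ converges in probability to the law of $(B,W,\tau\wedge t_1)$. Since $i\in S_{k(t)}$ if and only if $\tau_i<t$, Theorem \ref{thm:SE} is proved. \qed

\subsection{Proof of Theorem \ref{thm:amse}}\label{sec:pf2}

\subsubsection{The linear equation}

Let $\mathcal K$ be the linear part of the right side of \eqref{Heq}, and let $\alpha,\gamma$ for the moment denote the linear parts of \eqref{ag}. By \eqref{S2}, $\E[\alpha(\tau)^2Z_\tau^2;\tau<t]=\int\alpha^2(\delta-\kappa)\,ds$. Also,
\[
\int(\E\Psi_s)^2\,ds=\sup_{\|h\|_{L^2}=1}\Big(\E H\!\int h\,dW\Big)^2 .
\]
So if $H$ is supported on an event of probability $\pi$, H\"older's inequality gives $\|\mathcal KH\|_2\le C\pi^{1/4}\|H\|_2$. If $H$ is supported on $\{\tau\le s\}$, then so is $\mathcal KH$. Split $\{\tau<t\}$ according to short intervals of $\tau$, and add the block $\{\tau\ge t\}$, on which $\mathcal KH$ vanishes. Then $\mathcal K$ is block triangular, and its diagonal blocks have norm less than $1$. Hence \eqref{Heq} has a unique solution.

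For this solution we claim that
\begin{equation}\label{J}
\E[\Phi_sZ_s;\tau>s]+\delta\sigma_w^2M(s)=s/t .
\end{equation}
At $s=t$ this is \eqref{S3}. By It\^o's formula, \eqref{S2}, \eqref{diff} and \eqref{Heq}, the derivative of the left side is
\[
\E\Psi_s+\gamma vM'-\big(\alpha(\delta-\kappa)+\gamma vM'\big)=1/t .
\]

\subsubsection{Coefficient vectors}

Let $e_0,\dots,e_p$ be the standard basis of $\R^{p+1}$. For $i\in I_k$, define $d_i^k$ by requiring that $Ad_i^k=\tilde A_i^k$ and that $d_i^k-e_i$ be supported on $S_k$. Then
\begin{equation}\label{drec}
d_i^0=e_i,\qquad d_i^{k+1}=d_i^k-R_i^kd_j^k,\qquad \sum_{i\in I_k}\beta_id_i^k=(\beta_0,\ \beta-\hat\beta^k).
\end{equation}
By Lemma \ref{lem:RE}, whp and for all $k\le k(t)$, the matrices with the following columns satisfy
\begin{equation}\label{opn}
\big\|(d_i^k)_{i\in I_k}\big\|_{\rm op}\le C,\qquad \big\|(d_{j_l}^l)_{l\le k}\big\|_{\rm op}\le C .
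\end{equation}
For the second bound, note that the vectors $Ad_{j_l}^l$ are orthogonal and have norm $O(\sqrt p)$. In the martingale estimates below, we stop when \eqref{opn} or a bound of Lemma \ref{lem:bounds} first fails. Sums over $k$ run over $k<k(t)$. Sums and inner products within step $k$ run over $i\in I_{k+1}$.

\begin{lemma}\label{lem:pyth}
Let $\Phi^k,\Psi^k$ be vectors known at time $T_k$, with $\|\Phi^k\|^2\le Cp$, $|\Psi_i^k|\le C$ and $\Psi_0^k=0$. Put
\[
\Delta_k=\frac1{\xi_k}\Big(z_j\sum_i\Psi_i^kg_id_i^k+\langle\Pi_{k+1}\Phi^k,g\rangle d_j^k\Big).
\]
If $Y^0$ is known at time $T_0$ and $\|Y^0\|^2\le Cp$, then
\[
\Big\|Y^0+\sum_k\Delta_k\Big\|^2=\|Y^0\|^2+\sum_k\frac n{n-k}\Big((T_{k+1}-T_k)\|\Psi^k\|^2+\frac{\|\Pi_{k+1}\Phi^k\|^2}{n-k}\Big)+o_P(p).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{dnorm}
\sum_{i=1}^p\ \max_{k\le k(t):\,i\in I_k}\Big|\|d_i^k\|^2-\frac n{n-k}\Big|=o_P(p).
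\end{equation}
For $i\ge1$, \eqref{R} gives $R_i=-g_i/\xi+\tilde O(1/p)$ whp. So the increment of $\|d_i\|^2$ is
\[
\frac{\|d_j\|^2}{\xi^2}+\Big(\frac{2g_i\langle d_i,d_j\rangle}\xi+\frac{(g_i^2-1)\|d_j\|^2}{\xi^2}\Big)+\tilde O\Big(\frac{|\langle d_i,d_j\rangle|}p+p^{-3/2}\Big).
\]
By \eqref{opn}, $\sum_i\langle d_i,d_j\rangle^2\le C$. The last terms therefore sum to $\tilde O(\sqrt p)$ over $i$ and $k$. The middle terms are martingale increments whose variances sum to $O(1)$. By Doob's inequality, \eqref{dnorm} holds with $n/(n-k)$ replaced by $a_k=1+\sum_{l<k}\|d_{j_l}^l\|^2/\xi_l^2$. Each index is selected at most once, so $a_k=1+\sum_{l<k}a_l/(n-l)+o_P(1)$, uniformly in $k$. Gronwall's lemma gives \eqref{dnorm}.

The conditional mean of $\|\Delta_k\|^2$ is
\[
(T_{k+1}-T_k)\sum_i\Psi_i^2\|d_i\|^2+\|\Pi_{k+1}\Phi\|^2\|d_j\|^2/\xi^2+\tilde O(p^{-1/2}),
\]
and its conditional variance is $\tilde O(1)$. By \eqref{dnorm}, $\sum_k\|\Delta_k\|^2$ has the asserted value.

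It remains to bound $\sum_k\langle N^k,\Delta_k\rangle$, where $N^k=Y^0+\sum_{l<k}\Delta_l$. The variance of this martingale is at most $\tilde O(p)+C\,\E\sum_k\langle N^k,d_{j_k}^k\rangle^2$. Divide the steps into blocks of length $\sqrt p$, and replace $N^k$ by its value at the start of its block. The replacement costs $\tilde O(\sqrt p)$ per step. After it, \eqref{opn} bounds the sum over each block by $\tilde O(p)$. So the variance is $\tilde O(p^{3/2})=o(p^2)$.
\end{proof}

\subsubsection{The error as a martingale}

Fix $\eta>0$. Choose a martingale $\Phi_s^\circ=h(B)+\int_0^s\Psi^\circ dW$ with $\E(\Phi_t^\circ-H)^2\le\eta^2$, where $h$ is continuous and $\Psi^\circ$ is an adapted step process whose values are bounded continuous functions of $(B,W)$. For $i\ge1$, evaluate these processes at $(\beta_i,W_i)$ and put
\[
\Psi_i^k=\Psi^\circ_{T_k},\qquad \Phi_i^0=\Phi^\circ_{T_0},\qquad \Phi_i^{k+1}=\Phi_i^k+\Psi_i^kz_jg_i/\xi_k .
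\]
Then $\Phi_i^k-\Phi^\circ_{T_k}\to0$ in probability, uniformly in $i$ and $k$. For the noise column put $\Phi_0^k=\beta_0$ and $\Psi_0^k=0$.

Let $Y^k=\sum_{i\in I_k}\Phi_i^kd_i^k$. Since $H=B$ on $\{\tau\ge t\}$, \eqref{drec} and \eqref{opn} show that whp
\begin{equation}\label{end}
\big\|Y^{k(t)}-(\beta_0,\ \beta-\hat\beta^{k(t)})\big\|^2\le C\eta^2p .
\end{equation}
By \eqref{drec},
\[
Y^{k+1}-Y^k=\frac{z_j}{\xi}\sum_i\Psi_i^kg_id_i^k-\Big(\Phi_j^k+\sum_i\Phi_i^{k+1}R_i^k\Big)d_j^k .
\]
Insert \eqref{R}, and use $\sum_i\Psi_ig_i(\Pi_{k+1}g)_i=\sum_i\Psi_i+\tilde O(\sqrt p)$. We obtain $Y^{k+1}-Y^k=\Delta_k-\rho_kd_j^k$, where whp
\[
\rho_k=\Phi_j^k-\beta_j\frac{\langle\Phi^k,\beta\rangle}{V_{k+1}}-\frac{z_j}{\xi^2}\Big(\sum_i\Psi_i^k-\frac{\langle\Phi^k,z^k\rangle}{T_k}\Big)+\tilde O(p^{-1/2}).
\]
By the convergence of the empirical law,
\[
\frac1p\sum_k\rho_k^2\to\E\big[(\Phi_\tau^\circ-\gamma^\circ(\tau)B-\alpha^\circ(\tau)Z_\tau)^2;\tau<t\big],
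\]
where
\[
\gamma^\circ(s)=\frac{\E[\Phi_s^\circ B;\tau>s]+\delta\sigma_w^2}{v(s)},\qquad
\alpha^\circ(s)=\frac{\E[\Psi_s^\circ-\Phi_s^\circ Z_s/s;\tau>s]-\delta\sigma_w^2M(s)/s}{\delta-\kappa(s)} .
\]
By \eqref{J} and the It\^o isometry, $\gamma^\circ$ and $\alpha^\circ$ are within $C\eta$ of $\gamma$ and $\alpha$ in $L^2(ds)$. By \eqref{Heq} and \eqref{S2}, the limit above is at most $C\eta^2$. Then \eqref{opn} gives $\|\sum_k\rho_kd_{j_k}^k\|^2\le C\eta^2p$ whp. Here and in \eqref{end}, $C$ does not depend on $\eta$.

Thus $(\beta_0,\beta-\hat\beta^{k(t)})$ is within $C\eta\sqrt p$ of $Y^0+\sum_k\Delta_k$. Apply Lemma \ref{lem:pyth}, let $p\to\infty$, and then let $\eta\to0$. Under these limits, with $T_k\to s$,
\[
\frac1p\|\Pi_{k+1}\Phi^k\|^2\to\E[(\Phi_s-\gamma(s)B)^2;\tau>s]+\delta\sigma_w^2(1-\gamma(s))^2 .
\]
Subtracting $\beta_0^2/p\to\delta\sigma_w^2$ gives \eqref{amse}. \qed

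\subsection{Proof of Theorem \ref{thm:PT}}\label{sec:pf3}

Once few true variables are missing, OMP finds them quickly. The argument is Zhang's \cite{Zh}, and we include it in the form we need.

\begin{lemma}\label{lem:end}
Suppose that $c\|u\|^2\le\|Xu\|^2\le C\|u\|^2$ whenever $\|u\|_0\le s$. Let $y=X\beta'+w'$ and $m=|\supp\beta'\setminus S_k|$. For each $\rho>0$ there is $C_\rho$, depending only on $\rho,c,C$, with the following property. If $|S_k\cup\supp\beta'|+C_\rho m\le s$, then $\|r^l\|^2\le(1+\rho)\|w'\|^2$ for some $l\le k+C_\rho m$.
\end{lemma}

\begin{proof}
Let $J\subset\supp\beta'$, and let $r_J$ be the least squares residual on $S_k\cup J$. At a step $l\ge k$, adding all of $J$ would change the fit by some $Xu$. It satisfies
\[
\|r^l\|^2-\|r_J\|^2\le\|Xu\|^2=\langle r^l,Xu\rangle\le\|X^\top r^l\|_\infty\sqrt{|J|}\,\|u\| .
\]
So each step multiplies $(\|r^l\|^2-\|r_J\|^2)_+$ by at most $1-c/(C|J|)$.

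Let $J_i$ consist of the $2^i$ largest missing coordinates, or all of them if there are fewer, and let $J_{-1}=\emptyset$. Let $b_i$ be the sum of squares of the missing coordinates outside $J_i$. Then $\|r_{J_i}\|^2\le2Cb_i+2\|w'\|^2$. Put $\mu=16C/c$. Run stages $i=0,1,\dots$ of $N2^i$ steps each, with $N$ a large constant. The value $E_i$ of $(\|r\|^2-2\|w'\|^2)_+$ after stage $i$ satisfies
\[
E_i\le2Cb_i+E_{i-1}/(2\mu),\qquad E_{-1}\le2Cb_{-1}.
\]
End the round at the first $i$ with $b_{i-1}\ge\mu b_i$. Summing a geometric series gives $E_i\le4Cb_{i-1}/\mu$. The sum of squares $b'$ that is still missing obeys $cb'\le2\|r\|^2+2\|w'\|^2$, so $b'\le b_{i-1}/2+6\|w'\|^2/c$.

If $b'<b_{i-1}$, the round has found at least $2^{i-1}$ missing coordinates in at most $N2^{i+1}$ steps, and we begin a new round. Otherwise $b_{i-1}\le12\|w'\|^2/c$, and so $\|r\|^2\le5\|w'\|^2$. This bound is thus reached within $8Nm$ steps. Finally, apply the first paragraph with $J$ the set of all missing coordinates.
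\end{proof}

Let $w=0$. By \eqref{diff}, $\log\frac\delta{\delta-\kappa(t)}=\int_{t_0}^t\theta^{-2}ds$. So the integral converges if and only if $\kappa(\infty)<\delta$.

If $\kappa(t)<\kappa_1<\delta$, then Lemma \ref{lem:RE} at step $k(t)$ and Theorem \ref{thm:SE} give
\begin{equation}\label{vdecay}
v(t)\le C/t,\qquad C=C(\kappa_1,\delta).
\end{equation}
So $\kappa(\infty)<\delta$ implies $\PP(B\ne0,\tau=\infty)=0$ and $\kappa(\infty)=\Lambda$. Since always $\kappa(\infty)\le\min(\Lambda,\delta)$, we conclude that $\kappa(\infty)=\min(\Lambda,\delta)$. This proves the last assertion. By Theorem \ref{thm:SE}, the run lasts at least $(\min(\Lambda,\delta)-o(1))p$ steps. It lasts at most $n$ steps.

Suppose that $\Lambda<\delta$, and fix $\kappa_1\in(\Lambda,\delta)$. At step $k(t)$, the fraction of missing variables converges to $m_t=\PP(B\ne0,\tau>t)$, and $m_t\to0$ as $t\to\infty$. For large $t$, Lemma \ref{lem:end} applies with $s=\kappa_1p$, $w'=0$ and $\rho=1$. The residual then vanishes within $(\Lambda+C_1m_t+o(1))p$ steps. At that point $\hat\beta=\beta$ by Lemma \ref{lem:RE}. Letting $t\to\infty$ gives the length of the run.

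Suppose that $\Lambda>\delta$. For some $t$ and $c>0$, whp $|\supp\beta\cup S_{k(t)}|\ge n+cp$. The sets $S_k$ increase and have at most $n$ elements. Hence each of them misses at least $cp$ nonzero coordinates. Since $\|\beta\|_0/p\to\PP(B\ne0)$, the squares of any $cp$ nonzero coordinates sum to at least $c'p$. \qed

\subsection{Proof of Theorem \ref{thm:noise}}\label{sec:pf4}

Write $\sigma=\sigma_w$. Theorem \ref{thm:SE} allows the noise level to vary with $p$. A diagonal argument therefore shows that, for fixed $t$, the law of $(B,\one\{\tau\le t\})$ is continuous at $\sigma=0$. Also, \eqref{amse} gives, at any stopping level $\bar t$,
\begin{equation}\label{lb}
\AMSE(\bar t,\sigma)\ge\E H^2\ge\E[B^2;\tau>\bar t].
\end{equation}

If $\Lambda>\delta$, then $\PP(B\ne0\text{ or }\tau\le t)\ge\delta+c$ for some $t$ and all small $\sigma$. Since $\kappa<\delta$, we get $\PP(B\ne0,\tau>\bar t)\ge c$ for all $\bar t$. Now \eqref{lb} proves the second assertion. From here on $\Lambda<\delta$. We fix a large $t$, write $\kappa=\kappa(t)$, and let the constants in $O_t(\cdot)$ depend on $t$.

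\emph{Lower bound.} If $\bar t\le t$, then \eqref{lb} stays bounded away from zero as $\sigma\to0$. Suppose that $\bar t>t$ and $\AMSE(\bar t,\sigma)=O(\sigma^2)$. By \eqref{lb} and \eqref{ag}, $\gamma(s)=O_t(\sigma)$ for $s\le t$. The last term of \eqref{amse} is then at least
\[
(1-O_t(\sigma))\,\delta\sigma^2\int_0^\kappa\frac{\delta\,dx}{(\delta-x)^2}=(1-O_t(\sigma))\frac{\delta\kappa}{\delta-\kappa}\sigma^2 .
\]
Let $\sigma\to0$ and then $t\to\infty$.

\emph{Upper bound.} Let $S=S_{k(t)}$. Let $b$ be the vector of least squares coefficients of $w$ on $X_S$, and let $w'=w-Xb=\sigma_p\tilde A_0^{k(t)}$. We claim that for each fixed $\eta\in(0,1)$, whp,
\begin{gather}
\frac{\|b\|^2}p=\sigma^2\Big(\frac{\delta\kappa}{\delta-\kappa}+O_t(\sigma)\Big),\qquad \frac{\|w'\|^2}p=\sigma^2\big(\delta-\kappa+O_t(\sigma)\big),\label{n1}\\
\max_{|J|\le\eta p}\frac{\|X_J^\top w'\|^2}p\le\sigma^2\big(C\eta\log(e/\eta)+O_t(\sigma)\big).\label{n2}
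\end{gather}

For the first estimate, $b=\beta_0\sum_kR_0^kd_{j_k}^k$ by \eqref{drec}. By \eqref{rep1} and \eqref{R},
\[
\sqrt p\,R_0^k=-\sqrt p\,(\Pi_{k+1}g)_0/\xi_k+O_t(\sigma)(1+|z_j|).
\]
Since $\sum_kz_{j_k}^2=O_t(p)$, \eqref{opn} shows that the last terms contribute a vector of norm $O_t(\sigma^2\sqrt p)$ to $b$. For the first terms, apply Lemma \ref{lem:pyth} with $Y^0=0$, $\Psi=0$ and $\Phi=\sqrt p\,e_0$. Here $\|\Pi_{k+1}e_0-e_0\|=O_t(\sigma)$ and $\sum_kn/(n-k)^2\to\kappa/(\delta-\kappa)$.

The other two estimates follow from \eqref{cond} at the stopping time $k(t)$. It gives
\[
\tilde A^\top\tilde A_0=z\,z_0/T+\Pi G^\top G\Pi e_0 .
\]
This differs from $G^\top Ge_0$ by a vector of norm $O_t(\sigma p)$. Indeed, $\|z\|=O_t(\sqrt p)$, $z_0=O_t(\sigma\sqrt p)$, $\|G\|^2\le Cp$, and the unit vector removed by $\Pi$ has zeroth coordinate $O_t(\sigma)$. The zeroth entry of $G^\top Ge_0$ is $\|Ge_0\|^2=(\delta-\kappa+o(1))p$. Its other entries are $\|Ge_0\|$ times independent standard normal variables. This proves \eqref{n1} and \eqref{n2}.

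Fix $\rho>0$, and choose the stopping level $\bar t<t_*$ by $1/\bar t=(1+2\rho)\delta\sigma^2(\delta-\kappa)$. Apply Lemma \ref{lem:end} to $y=X(\beta+b)+w'$. If $t$ is large, depending on $\rho$ and $\eta$, and $\sigma$ is small, then whp
\[
|(S_{k(\bar t)}\cup\supp\beta)\setminus S|\le\eta p,\qquad \|r^{k(\bar t)}\|^2\le(1+3\rho)\|w'\|^2 .
\]
Put $u=\beta+b-\hat\beta^{k(\bar t)}$, so that $r^{k(\bar t)}=Xu+w'$. For small $\eta$, Lemma \ref{lem:RE} gives
\[
c\|u\|^2\le\|Xu\|^2\le3\rho\|w'\|^2+2|\langle u,X^\top w'\rangle| .
\]
Since $X_S^\top w'=0$, \eqref{n1} and \eqref{n2} imply
\[
\|u\|^2\le C\big(\rho+\eta\log(e/\eta)+O_t(\sigma)\big)\sigma^2p,
\]
with $C$ independent of $t$, $\rho$ and $\eta$. Finally $\|\hat\beta^{k(\bar t)}-\beta\|\le\|b\|+\|u\|$. Let $\sigma\to0$, then $t\to\infty$, and then $\rho,\eta\to0$. \qed

\subsection{Proof of Theorem \ref{thm:range}}\label{sec:pf5}

We have $\theta(t)<\infty$ for almost every $t$, while $W_t$ is unbounded. So $\PP(B=0,\tau<\infty)>0$ and $\Lambda>\epsilon$.

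Fix $\kappa_1\in(\epsilon,\min(1,\delta))$, and consider a time $t$ with $\kappa(t)<\kappa_1$. The probabilities $\pi_i=\PP(|B|=2^{-i},\tau>t)$ satisfy $\pi_i\le\min(1/J,\,4^iv(t))$. Therefore
\[
\E[|B|;\tau>t]=\sum_i2^{-i}\pi_i\le\min\big(C\sqrt{v(t)/J},\ 2^Jv(t)\big).
\]
By \eqref{S3}, $1\le\theta(t)\,\E[|B|;\tau>t]$. With \eqref{vdecay}, this gives
\[
\theta(t)\ge c\max\big(\sqrt{Jt},\ 2^{-J}t\big).
\]
On $\{B=0\}$ we have $Z=W$, and $t_0\ge1$ for large $J$. Splitting time into dyadic intervals, the probability that $|W_t|$ ever reaches this lower bound is at most
\[
\sum_{i\ge0}C\exp\big(-c\max(J,2^{i-2J})\big)\le Ce^{-cJ}.
\]
Hence $\kappa(t)\le\epsilon+\PP(B=0,\tau\le t)\le\epsilon+Ce^{-cJ}$ as long as $\kappa(t)<\kappa_1$. For large $J$ the right side is smaller than $\kappa_1$. By continuity of $\kappa$, the bound holds for all $t$, and $\Lambda\le\epsilon+Ce^{-cJ}$. \qed

\end{document}
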